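\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\M}{\mathcal M}
\newcommand{\Sm}{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Dimension free bounds on symmetric spaces]{Dimension free maximal inequalities on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dimension-free estimates, Hardy--Littlewood maximal function, symmetric spaces, UMD lattices}
\subjclass[2020]{Primary: 43A85, 42B25. Secondary: 22E30, 43A90}

\begin{document}

\begin{abstract}
We prove that the centered Hardy--Littlewood maximal operator is bounded on $L^p$, $1<p<\infty$, with a single constant for all Riemannian symmetric spaces of noncompact type. The constant does not depend on the dimension, the rank, or the scaling of the irreducible factors. The same holds for the Fefferman--Stein inequality and for functions with values in a UMD lattice. The main step is a decay estimate of every order, uniform over all these spaces, for the spherical transform of a smooth majorant of the ball.
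\end{abstract}

\maketitle

\section{Introduction}

The centered Hardy--Littlewood maximal function of a locally integrable function $f$ on a Riemannian manifold $X$ is
\[
\M f(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f(y)|\,dy ,
\]
where $B(x,r)$ is the geodesic ball and $|B(x,r)|$ is its volume. When $X=\R^n$, covering arguments give $L^p$ bounds that deteriorate as $n$ grows. Stein \cite{St2} discovered that this loss can be avoided:
\[
\|\M\|_{L^p(\R^n)\to L^p(\R^n)}\le C(p)\qquad(1<p\le\infty),
\]
with $C(p)$ independent of $n$. The proof appears in his paper with Str\"omberg \cite{SS}.

The same question has since been asked in many other geometries. We mention the work of Bourgain \cite{Bo} on convex bodies, of Zienkiewicz \cite{Z} on the Heisenberg group, and the recent solution of Stein's problem for Euclidean balls in $\Z^n$ by Jin and Su \cite{JS} and by Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}. In another direction, Deleaval and Kriegler removed the dimension from the vector-valued inequality of Fefferman and Stein \cite{FS}.

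\begin{theorem}[\cite{DK}]\label{thm:DK}
For $1<p,q<\infty$, the operator $(f_i)\mapsto(\M f_i)$ is bounded on $L^p(\R^n;\ell^q)$ by a constant that depends only on $p$ and $q$.
\end{theorem}

They also replaced $\ell^q$ by an arbitrary UMD lattice. Ganguly and Ghosh \cite{GG} proved both results on the Heisenberg group.

This article concerns symmetric spaces of noncompact type, where balls grow exponentially and the volume is not doubling. On each such space $\M$ is bounded on $L^p$ for $p>1$, by Clerc and Stein \cite{CS}, and of weak type $(1,1)$, by Str\"omberg \cite{Str}. The constants in these theorems depend on the space. Li and Lohou\'e \cite{LL} showed that the weak type constant of the real hyperbolic space of dimension $n$ is $O(n\log n)$. The closest predecessor of our work is the theorem of Li \cite{Li}, which gives dimension free $L^p$ bounds on real and complex hyperbolic spaces. These spaces have rank one. To our knowledge the problem has remained open in higher rank, even for scalar functions on $SL(n,\R)/SO(n)$ or on products of hyperbolic planes.

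We solve it for all these spaces at once. Throughout, a \emph{symmetric space} is a Riemannian product
\begin{equation}\label{eq:product}
X=\R^{n_0}\times X_1\times\dots\times X_d\qquad(n_0,d\ge0),
\end{equation}
where each $X_i$ is an irreducible symmetric space of noncompact type with an arbitrary invariant metric. These are exactly the simply connected Riemannian symmetric spaces of nonpositive curvature.

\begin{theorem}\label{thm:main}
Let $1<p,q<\infty$. There is a constant $C(p,q)$ such that
\[
\biggl\|\Bigl(\sum_{i}|\M f_i|^q\Bigr)^{1/q}\biggr\|_{L^p(X)}\le C(p,q)\,\biggl\|\Bigl(\sum_{i}|f_i|^q\Bigr)^{1/q}\biggr\|_{L^p(X)}
\]
for every symmetric space $X$ and every sequence $(f_i)\in L^p(X;\ell^q)$. In particular, $\|\M\|_{L^p(X)\to L^p(X)}\le C(p)$ for every $X$.
\end{theorem}

Now let $Z$ be a Banach lattice of measurable functions on a $\sigma$-finite measure space $\Omega$. It is a \emph{UMD lattice} if the Hilbert transform is bounded on $L^2(\R;Z)$. We regard $f\in L^p(X;Z)$ as a function of $(x,\omega)\in X\times\Omega$, and we let $\M$ and all other operators act in the variable $x$.

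\begin{theorem}\label{thm:UMD}
Let $1<p<\infty$ and let $Z$ be a UMD lattice. There is a constant $C(p,Z)$ such that, for every symmetric space $X$,
\[
\|\M f\|_{L^p(X;Z)}\le C(p,Z)\,\|f\|_{L^p(X;Z)} .
\]
\end{theorem}

We take the plan of the proof from Ganguly and Ghosh \cite{GG}. They cut a spherical mean into frequency-localized pieces, following M\"uller and Seeger \cite{MS}, and estimate each piece twice. First, it is dominated pointwise by a known maximal function, at the cost of a fixed power of the frequency. Second, its $L^2$ norm decays like a negative power of the frequency; this estimate comes from oscillatory integrals and not from special functions. If the second power is large enough, vector-valued interpolation reaches any given $p$ and $q$. This scheme goes back to Rubio de Francia \cite{R1} and is also used in \cite{DK}. The constants are then made uniform by rotations, which reduce the problem to a space of fixed dimension.

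In higher rank the isotropy group is not transitive on spheres, and this last reduction is not available. We therefore make both estimates uniform from the start, and we carry out the reduction of dimension inside the oscillatory integral, where it leads to a single geodesic. To do so we replace the ball by a smooth kernel. Fix a base point $o\in X$ and put
\begin{equation}\label{eq:kernel}
\Phi(x)=\tfrac12d(x,o)^2,\qquad w(u)=\frac1{e^{u/2}+e^{3u}},\qquad
k_{\nu,t}=\frac{w(\Phi/t-\nu)}{c_{\nu,t}},
\end{equation}
where $\nu\in\R$, $t>0$, and $c_{\nu,t}$ is chosen so that $\int_Xk_{\nu,t}=1$. We shall see that the normalized indicator of any ball centered at $o$ is at most $18k_{\nu,t}$ for suitable $\nu$ and $t$. In the next statement, $\widehat k$ is the spherical transform of $k$ and $\rho$ is the half sum of the positive roots; both are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:decay}
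For every integer $m\ge1$ there is a constant $C(m)$ such that
\[
|\widehat k_{\nu,t}(\lambda)|\le C(m)\bigl(1+t(|\lambda|^2+|\rho|^2)\bigr)^{-m}
\]
for every symmetric space $X$, all $\nu\in\R$, all $t>0$ and all real spectral parameters $\lambda$.
\end{theorem}

Theorem \ref{thm:decay} supplies the $L^2$ estimate. The pointwise estimate comes from the fact that $k_{\nu,t}$ nearly solves a diffusion equation, with an error that is controlled by concentration of measure on the Weyl chamber. Three further ideas have earlier sources. Ball averages are compared with the heat semigroup or its resolvent in \cite{SS,LL,Li}. Log-concavity is used to obtain uniform Fourier estimates in \cite{Bo}. Large balls are treated through the smallness of their convolution norms in \cite{CS}.

The symbol $C(\cdot)$ denotes a constant that depends only on the listed parameters and may change between occurrences, and $C$ denotes an absolute constant. No such constant depends on $X$, $\nu$ or $t$.

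\section{Preliminaries}\label{sec:prelim}

The standard facts about symmetric spaces that we use can be found in \cite[Chapters I, II, IV]{He1} and \cite[Chapter III]{He2}.

\subsection{Structure of symmetric spaces}
Let $n=\dim X$. Write $X=G/K$ and $o=eK$, where $G$ is the product of $\R^{n_0}$ and the identity components of the isometry groups of the $X_i$. Let $\vartheta$ be the Cartan involution and $\mathfrak g=\mathfrak k\oplus\fp$ the Cartan decomposition. The Riemannian inner product on $\fp=T_oX$ extends to a $K$-invariant inner product on $\mathfrak g$ for which $\ad v$ is symmetric whenever $v\in\fp$.

Fix a maximal abelian subspace $\fa\subset\fp$, which contains $\R^{n_0}$, and identify it with its dual. Let $\fa^+$ be an open Weyl chamber. Sums and products over $\alpha$ run over the positive roots, $m_\alpha$ are the multiplicities, and $\rho=\frac12\sum m_\alpha\alpha$. Thus $n=\dim\fa+\sum m_\alpha$.

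Each $x\in X$ lies in $K\exp(H)\cdot o$ for a unique $H=H(x)\in\overline{\fa^+}$, and $d(x,o)=|H|$. We call a function \emph{radial} if it is $K$-invariant, and we also view it as a function of $H$. For such functions
\begin{equation}\label{eq:polar}
\int_Xh\,dx=\mathrm{const}\int_{\fa^+}h(H)\prod_\alpha(\sinh\alpha(H))^{m_\alpha}\,dH .
\end{equation}
The function $\Phi$ is smooth, and
\begin{equation}\label{eq:Phi}
|\nabla\Phi|^2=2\Phi,\qquad\Delta\Phi=n+U,\qquad
U=\sum_\alpha m_\alpha\bigl(\alpha(H)\coth\alpha(H)-1\bigr).
\end{equation}

A subscript $i\ge1$ refers to the factor $X_i$, so that $|\rho|^2=\sum|\rho_i|^2$. Let $a_i$ be the greatest length of a root of $X_i$, and define
\[
Y(x)=\Bigl(\sum_{i=1}^da_i^2|H_i|^2\Bigr)^{1/2}.
\]

\begin{lemma}\label{lem:roots}
The following statements hold.
\begin{enumerate}
\item[(i)] $a_i\le2|\rho_i|$, \ $a_i^2n_i\le32|\rho_i|^2$, \ and \ $0\le U_i\le2|\rho_i||H_i|$.
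\item[(ii)] $U$ and $Y$ are $2|\rho|$-Lipschitz functions of $H$.
\item[(iii)] $\|\ad v\|\le Y(\exp v\cdot o)\le2|\rho||v|$ for $v\in\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sum m_\alpha|\alpha(H)|$ is invariant under the Weyl group and equals $2\rho(H)$ on $\fa^+$. Hence it is at most $2|\rho||H|$ on all of $\fa$. Since $s\coth s-1$ is nonnegative, $1$-Lipschitz and vanishes at $0$, this gives the assertions about $U$ and $U_i$.

It also gives $|\sum\epsilon_\alpha m_\alpha\alpha|\le2|\rho|$ for every choice of signs $\epsilon_\alpha$. Averaging the square over the signs, we get $\sum m_\alpha^2|\alpha|^2\le4|\rho|^2$. Apply this to $X_i$. It shows that $a_i\le2|\rho_i|$. In an irreducible root system, reduced or not, every root has length at least half the greatest length, and the rank is at most the number of positive roots. Summing over the roots of $X_i$, we obtain $a_i^2n_i\le8\sum m_\alpha|\alpha|^2\le32|\rho_i|^2$.

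The remaining assertions follow from $a_i\le2|\rho|$ and $\|\ad H\|=\max_\alpha|\alpha(H)|$.
\end{proof}

We shall also use Iwasawa coordinates. Each $x\in X$ is uniquely $y\exp(A(x))\cdot o$, with $y$ in the nilpotent group $N$ and $A(x)\in\fa$, and $dx=e^{-2\rho(A)}\,dy\,dA$. For $\lambda\in\fa$ the spherical function is
\[
\varphi_\lambda(x)=\int_Ke^{(i\lambda+\rho)(A(\sigma x))}\,d\sigma .
\]
It satisfies $|\varphi_\lambda|\le\varphi_0\le1$ and $-\Delta\varphi_\lambda=\mu\varphi_\lambda$, where from now on
\[
\mu=\mu(\lambda)=|\lambda|^2+|\rho|^2 .
\]
Moreover $\int_Ke^{2\rho(A(\sigma x))}d\sigma=1$. So for radial $h\in L^1(X)$,
\begin{equation}\label{eq:transform}
\widehat h(\lambda):=\int_Xh\varphi_\lambda\,dx=\int_Xh\,e^{(i\lambda+\rho)(A)}dx,\qquad
\int_Xh\,e^{2\rho(A)}dx=\int_Xh\,dx .
\end{equation}

For such $h$ we write $f*h(g\cdot o)=\int_Xf(g\cdot x)h(x)\,dx$. Then $\|f*h\|_p\le\|h\|_1\|f\|_p$. Let $L=-\Delta$. By the Plancherel theorem, each $f\in L^2(X)$ determines a positive measure $\pi_f$ on $\fa$, of mass $\|f\|_2^2$, such that
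\begin{equation}\label{eq:plancherel}
\|(F(L)f)*h\|_2^2=\int_\fa|F(\mu)\widehat h(\lambda)|^2\,d\pi_f(\lambda)
\end{equation}
for all bounded Borel functions $F$.

The heat semigroup $P_s=e^{-sL}$ is a symmetric diffusion semigroup, and $L\ge|\rho|^2$. By the Riesz--Thorin theorem,
\begin{equation}\label{eq:heatgap}
\|P_s\|_{L^p\to L^p}\le e^{-c_ps|\rho|^2},\qquad c_p=2\min(1/p,\,1-1/p).
\end{equation}
Put $P^*f=\sup_{s>0}P_s|f|$. The following result is due to Stein \cite{St1} in the scalar case and to Xu \cite[Theorem 2]{X} for lattices.

\begin{theorem}\label{thm:heat}
If $1<p<\infty$ and $Z$ is a UMD lattice, then
\[
\|P^*f\|_{L^p(X;Z)}\le C(p,Z)\|f\|_{L^p(X;Z)}.
\]
\end{theorem}

The cited theorem applies to every symmetric diffusion semigroup on a $\sigma$-finite measure space, since such semigroups are analytic on $L^p$ \cite{St1}. The constant can be taken independent of $X$: otherwise the theorem would fail for the heat semigroup on a countable disjoint union of symmetric spaces.

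\subsection{Smoothed ball means and their decomposition}
Write $w=e^{-\Psi}$. The function $\Psi$ is convex, $\frac12\le\Psi'\le3$, and all derivatives of $\Psi$ of positive order are bounded. When $\nu$ and $t$ are fixed we abbreviate
\[
u=\Phi/t-\nu,\qquad k=k_{\nu,t},\qquad \E F=\int_XFk\,dx,\qquad\Lambda=1+t|\rho|^2 .
\]
The kernel $k$ has Gaussian decay, while the volume of balls and the other factors in our integrands grow at most exponentially. This justifies the differentiations under the integral sign and the integrations by parts below.

\begin{lemma}\label{lem:conc}
If $F$ is a $2|\rho|$-Lipschitz function of $H$, then
\[
\E\,e^{s(F-\E F)}\le e^{4s^2t|\rho|^2}\qquad(s\in\R).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:polar}, the law of $H$ under $k\,dx$ has a density proportional to $e^{-W}$ on the convex cone $\fa^+$, where
\[
W(H)=\Psi\Bigl(\frac{|H|^2}{2t}-\nu\Bigr)-\sum_\alpha m_\alpha\log\sinh\alpha(H).
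\]
Since $\log\sinh$ is concave, the Hessian of $W$ is at least $1/(2t)$. Now recall that if $\nabla^2W\ge\gamma>0$ on an open convex set, then the probability measure proportional to $e^{-W}$ satisfies $\E e^{F-\E F}\le\exp(\|F\|_{\rm Lip}^2/2\gamma)$; see \cite{BL}.
\end{proof}

\begin{lemma}\label{lem:pde}
There are smooth radial functions $\widetilde k=\widetilde k_{\nu,t}$ and $b=b_{\nu,t}$ such that
\begin{equation}\label{eq:pde}
2t\,\partial_tk=t\Delta\widetilde k+b,\qquad\tfrac13k\le\widetilde k\le2k,\qquad b=(U-\E U)k .
\end{equation}
Furthermore $\|b\|_1\le3|\rho|\sqrt t$, and for fixed $\nu$ and $f\in L^2(X)$ we have $f*k_{\nu,t}\to f$ in $L^2(X)$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $\widetilde w(u)=\int_u^\infty w$. From $\frac12w\le-w'\le3w$ we get $\frac13w\le\widetilde w\le2w$. By \eqref{eq:Phi},
\[
t\Delta[\widetilde w(u)]=-\frac{2\Phi}t\,w'(u)-(n+U)w(u)=2t\,\partial_t[w(u)]-(n+U)w(u).
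\]
Integration over $X$ gives $2t\,\partial_t\log c_{\nu,t}=n+\E U$. So \eqref{eq:pde} holds with $\widetilde k=\widetilde w(u)/c_{\nu,t}$. By Lemmas \ref{lem:roots} and \ref{lem:conc}, the variance of $U$ is at most $8t|\rho|^2$, which bounds $\|b\|_1$. Finally, the substitution $x=\exp(\sqrt t\,v)\cdot o$ shows that the probability densities $k_{\nu,t}$ concentrate at $o$ as $t\to0$.
\end{proof}

Fix an arbitrary real sequence $(\nu_j)_{j\in\Z}$, let $I_j=[2^j,2^{j+2}]$, and define
\[
\Sm f=\sup_{j\in\Z}\,\sup_{t\in I_j}|f*k_{\nu_j,t}| .
\]
None of our estimates will depend on $(\nu_j)$. We decompose $\Sm$ by means of the resolvents
\begin{equation}\label{eq:resolvent}
R_j=(I+2^jL)^{-1}=2^{-j}\int_0^\infty e^{-2^{-j}s}P_s\,ds .
\end{equation}
Let $m\ge1$ be an integer, to be chosen later, and set
\[
\Pi_j=I-(I-R_j^2)^m,\qquad Q_{j,0}=\Pi_j,\qquad Q_{j,l}=\Pi_{j-l}-\Pi_{j-l+1}\quad(l\ge1).
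\]
For $f\in L^2(X)$ the series $\sum_{l\ge0}Q_{j,l}f$ converges to $f$ in $L^2(X)$. As the kernels belong to $L^2(X)$, it follows that
\begin{equation}\label{eq:decomp}
\Sm f\le\sum_{l\ge0}M_lf,\qquad M_lf=\sup_{j\in\Z}\,\sup_{t\in I_j}|(Q_{j,l}f)*k_{\nu_j,t}| .
\end{equation}

\section{Proof of main results}

We first prove Theorem \ref{thm:decay}. We then estimate the pieces $M_l$ and interpolate. The last two subsections compare $\M$ with $\Sm$ and deduce Theorems \ref{thm:main} and \ref{thm:UMD}.

\subsection{Decay of the spherical transform}
Integration by parts along geodesics will give decay in $\lambda$ at the cost of powers of $\Lambda$. The first lemma allows us to absorb that cost.

\begin{lemma}\label{lem:gap}
For all $\lambda\in\fa$ we have $|\widehat k_{\nu,t}(\lambda)|\le e^{-t|\rho|^2/156}$.
\end{lemma}

\begin{proof}
It suffices to treat $\lambda=0$. Fix $\nu$ and put $y(t)=-\log\E\varphi_0\ge0$. Let $\E'$ be the expectation for the probability density $e^{y}\varphi_0k$. Pairing \eqref{eq:pde} with $\varphi_0$ gives
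\[
2ty'=t|\rho|^2e^y\int_X\widetilde k\varphi_0\,dx-\E'(U-\E U)\ge\tfrac13t|\rho|^2-\E'(U-\E U).
\]
By Jensen's inequality, the bound $\varphi_0\le1$ and Lemma \ref{lem:conc},
\[
s\,\E'(U-\E U)\le\log\E'e^{s(U-\E U)}\le y+4s^2t|\rho|^2\qquad(s>0).
\]
Take $s=1/24$. We obtain $ty'+12y\ge t|\rho|^2/12$, that is, $(t^{12}y)'\ge t^{12}|\rho|^2/12$. Since $y\ge0$, integration from $0$ yields $y\ge t|\rho|^2/156$.
\end{proof}

Next we bound the derivatives of $\Phi$ along a geodesic. We use the convention $0^0=1$.

\begin{lemma}\label{lem:geodesic}
Let $\gamma$ be a geodesic of unit speed. For every integer $j\ge2$,
\[
\Bigl|\frac{d^j}{ds^j}\Phi(\gamma(s))\Bigr|\le C(j)\,|\rho|^{j-2}\bigl(1+Y(\gamma(s))\bigr)^{2j-2}.
\]
\end{lemma}

\begin{proof}
Write $\gamma(s)=g\exp(s\xi)\cdot o$ with $g\in G$, $\xi\in\fp$ and $|\xi|=1$. Define $v(s)\in\fp$ by
\[
\exp v(s)\cdot o=\exp(-s\xi)g^{-1}\cdot o .
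\]
The group $G$ preserves distances in each factor of \eqref{eq:product}. Hence $\Phi(\gamma(s))=\frac12|v(s)|^2$ and $Y(\gamma(s))=Y(\exp v(s)\cdot o)$.

Applying the map $g\cdot o\mapsto g\vartheta(g)^{-1}$, we get
\[
\exp(2v(s))=\exp(-s\xi)\exp(2v(0))\exp(-s\xi).
\]
Taking left logarithmic derivatives, we find
\[
\frac{1-e^{-2\ad v}}{\ad v}\,v'=-(e^{-2\ad v}+1)\xi .
\]
In other words,
\begin{equation}\label{eq:ode}
v'=-\mathcal F(v),\qquad\mathcal F(v)=F(\ad v)\xi,\qquad F(z)=z\coth z .
\end{equation}
The operator $F(\ad v)$ is symmetric and fixes $v$. Therefore $\frac d{ds}\Phi(\gamma(s))=-\langle v(s),\xi\rangle$.

Fix $s$ and put $T=1+Y(\gamma(s))$. By Lemma \ref{lem:roots}(iii), the spectrum of $\ad v(s)$ lies in $[1-T,T-1]$. Let $\Gamma$ be the boundary of the rectangle $|\operatorname{Re}z|\le T$, $|\operatorname{Im}z|\le1$. For $v$ near $v(s)$,
\[
\mathcal F(v)=\frac1{2\pi i}\int_\Gamma F(z)(z-\ad v)^{-1}\xi\,dz .
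\]
The contour has length at most $8T$. On it $|F|\le CT$, and the resolvent of $\ad v(s)$ has norm at most $1$. Differentiate under the integral and use $\|\ad\eta\|\le2|\rho||\eta|$ for $\eta\in\fp$. This shows that the $i$-th derivative of $\mathcal F$ at $v(s)$, as a multilinear map, has norm at most $C(i)|\rho|^iT^2$ for every $i\ge0$.

By \eqref{eq:ode} and the chain rule, $v^{(j+1)}$ is a linear combination of terms $D^i\mathcal F(v)[v^{(j_1)},\dots,v^{(j_i)}]$ with $j_1+\dots+j_i=j$. Induction gives
\[
|v^{(j)}(s)|\le C(j)|\rho|^{j-1}T^{2j}\qquad(j\ge1).
\]
The lemma follows, because the $j$-th derivative of $\Phi\circ\gamma$ is $-\langle v^{(j-1)},\xi\rangle$.
\end{proof}

Given a unit vector $\xi\in\fa$, let $\partial$ be the vector field defined in Iwasawa coordinates by
\[
\partial f(y\exp A\cdot o)=\frac d{ds}\Big|_{s=0}f(y\exp(A+s\xi)\cdot o).
\]
Its integral curves are geodesics of unit speed. From $dx=e^{-2\rho(A)}dy\,dA$ we get
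\begin{equation}\label{eq:parts}
\int_X\partial f\,dx=2\rho(\xi)\int_Xf\,dx .
\end{equation}

\begin{lemma}\label{lem:moments}
For every unit vector $\xi\in\fa$ and every integer $m\ge1$,
\[
\Bigl(\int_X\frac{|\partial^mk|^2}k\,dx\Bigr)^{1/2}\le C(m)\,t^{-m/2}\Lambda^{3m}.
\]
\end{lemma}

\begin{proof}
Write $\|F\|_{(s)}=(\E|F|^s)^{1/s}$. We begin with the moments of $Y$. The function $\psi=\frac12Y^2=\sum a_i^2\Phi_i$ is smooth and satisfies $\nabla\psi\cdot\nabla\Phi=Y^2$. By \eqref{eq:Phi} and Lemma \ref{lem:roots}(i),
\[
\Delta\psi=\sum_ia_i^2(n_i+U_i)\le32|\rho|^2+2Y\sum_ia_i|\rho_i|\le32|\rho|^2+4|\rho|^2Y .
\]
Since $\nabla k=-t^{-1}\Psi'(u)\,k\,\nabla\Phi$, Green's formula gives
\[
\frac1{2t}\,\E Y^2\le\frac1t\,\E[\Psi'(u)Y^2]=\E\,\Delta\psi\le32|\rho|^2+4|\rho|^2\,\E Y .
\]
Thus $\|Y\|_{(2)}\le C\Lambda$. By Lemmas \ref{lem:roots}(ii) and \ref{lem:conc} it follows that $\|Y\|_{(s)}\le C(s)\Lambda$ for all $1\le s<\infty$. Lemma \ref{lem:geodesic} now yields
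\begin{equation}\label{eq:higher}
\|\partial^j\Phi\|_{(s)}\le C(j,s)\,|\rho|^{j-2}\Lambda^{2j-2}\qquad(j\ge2).
\end{equation}

To handle the first derivative, let $s\ge2$ be an even integer and apply \eqref{eq:parts} to $f=k\,(\partial\Phi)^{s-1}$. We get
\[
\frac1t\,\E[\Psi'(u)(\partial\Phi)^s]=(s-1)\,\E[\partial^2\Phi\,(\partial\Phi)^{s-2}]-2\rho(\xi)\,\E[(\partial\Phi)^{s-1}].
\]
By H\"older's inequality and \eqref{eq:higher}, the number $B=\|\partial\Phi\|_{(s)}$ satisfies $B^2\le C(s)t\Lambda^2+4t|\rho|B$. Since $\sqrt t\,|\rho|\le\Lambda^{1/2}$, we conclude that $B\le C(s)\sqrt t\,\Lambda$. Together with \eqref{eq:higher}, this gives
\[
\|\partial^ju\|_{(s)}\le C(j,s)\,t^{-j/2}\Lambda^{3j}\qquad(j\ge1).
\]

Finally, $k$ is a constant multiple of $e^{-\Psi(u)}$ and the derivatives of $\Psi$ are bounded. Hence $|\partial^mk|/k$ is at most $C(m)$ times the sum of the products $|\partial^{j_1}u|\cdots|\partial^{j_i}u|$ with $j_1+\dots+j_i=m$ and all $j_1,\dots,j_i\ge1$. H\"older's inequality completes the proof.
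\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Since $|\widehat k|\le1$, we may assume that $t\mu\ge1$. Let $\xi$ be the unit vector in the direction of the longer of $\lambda$ and $\rho$. Then $|(\rho-i\lambda)(\xi)|^2\ge\mu/2$. By \eqref{eq:transform} and $4m$ applications of \eqref{eq:parts},
\[
\bigl((\rho-i\lambda)(\xi)\bigr)^{4m}\,\widehat k(\lambda)=\int_X(\partial^{4m}k)\,e^{(i\lambda+\rho)(A)}dx .
\]
We have $\int_Xke^{2\rho(A)}dx=1$ by \eqref{eq:transform}. So the Cauchy--Schwarz inequality and Lemma \ref{lem:moments} give
\[
|\widehat k(\lambda)|\le C(m)\,(t\mu)^{-2m}\Lambda^{12m}.
\]
The geometric mean of this bound and that of Lemma \ref{lem:gap} is
\[
C(m)\,(t\mu)^{-m}\Lambda^{6m}e^{-t|\rho|^2/312}\le C(m)\,(t\mu)^{-m}.\qedhere
\]
\end{proof}

\subsection{Vector-valued smoothed maximal function}
We now prove the two estimates for the pieces $M_l$ in \eqref{eq:decomp}. The first is the gain on $L^2$.

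\begin{prop}\label{prop:L2}
For $l\ge1$ and $f\in L^2(X)$,
\[
\|M_lf\|_2\le C(m)\,2^{l(1-m/2)}\|f\|_2 .
\]
\end{prop}

\begin{proof}
Let $F_j(t)=(Q_{j,l}f)*k_{\nu_j,t}$ and $\delta=2^{-ml}$. By the fundamental theorem of calculus,
\[
(M_lf)^2\le\sum_j\Bigl(|F_j(2^j)|^2+\int_{I_j}\bigl(\delta^{-1}|F_j(t)|^2+\delta\,|tF_j'(t)|^2\bigr)\frac{dt}t\Bigr).
\]
Put $z_j=2^{j-l}\mu$. The multiplier $q_j$ of $Q_{j,l}$ satisfies $|q_j|\le C(m)\min(z_j^m,z_j^{-2})$. Theorem \ref{thm:decay}, applied with $m+1$, gives
\[
\sum_j\sup_{t\in I_j}|\widehat k_{\nu_j,t}\,q_j|^2\le C(m)\,2^{-2ml}\sum_j\frac{(2^j\mu)^{2m}}{(1+2^j\mu)^{2m+2}}\le C(m)\,2^{-2ml}.
\]
By Lemma \ref{lem:pde} we have $|2t\,\partial_t\widehat k|\le2t\mu+3|\rho|\sqrt t\le C(1+t\mu)$. Hence
\[
\sum_j\sup_{t\in I_j}|t\,\partial_t\widehat k_{\nu_j,t}\,q_j|^2\le C(m)\sum_j(1+2^lz_j)^2\min(z_j^{2m},z_j^{-4})\le C(m)\,2^{2l}.
\]
Integrating over $X$ and using \eqref{eq:plancherel}, we obtain
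\[
\|M_lf\|_2^2\le C(m)\bigl(2^{-ml}+2^{(2-m)l}\bigr)\|f\|_2^2.\qedhere
\]
\end{proof}

The second estimate is pointwise. With $b_{\nu,s}$ as in Lemma \ref{lem:pde}, define the kernels $B_j$ and the positive linear operator $\mathcal E$ by
\[
B_j=\int_0^{2^{j+2}}|b_{\nu_j,s}|\,\frac{ds}{2s},\qquad\mathcal Eg=\sum_{j\in\Z}(R_jg)*B_j .
\]
Lemma \ref{lem:pde} gives $\|B_j\|_1\le6|\rho|2^{j/2}$. By \eqref{eq:heatgap} and \eqref{eq:resolvent},
\begin{equation}\label{eq:E}
\|\mathcal E\|_{L^p\to L^p}\le\sum_{j\in\Z}\frac{6|\rho|2^{j/2}}{1+c_p2^j|\rho|^2}\le C(p)\qquad(1<p<\infty).
\end{equation}

\begin{prop}\label{prop:pointwise}
For $l\ge0$ and $f\in L^2(X)$ we have, almost everywhere,
\[
M_lf\le C(m)\,2^l\bigl(P^*g+\mathcal Eg\bigr),\qquad\text{where }g=P^*f .
\]
Consequently, if $1<p<\infty$ and $Z$ is a UMD lattice, then
\begin{equation}\label{eq:crude}
\|M_lf\|_{L^p(X;Z)}\le C(m,p,Z)\,2^l\,\|f\|_{L^p(X;Z)} .
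\end{equation}
\end{prop}

\begin{proof}
Each $\Pi_i$ is a linear combination of $R_i^2,R_i^4,\dots,R_i^{2m}$, and each positive power of $R_i$ is an average of the operators $P_s$. Hence $|\Pi_if|\le2^mR_ig$. By \eqref{eq:resolvent}, $R_ig\le2^{j-i}R_jg$ whenever $i\le j$. Therefore
\begin{equation}\label{eq:Q}
|Q_{j,l}f|\le2^{m+1}\,2^l\,v,\qquad\text{where }v=R_jg .
\end{equation}

The function $v$ is nonnegative and lies in the domain of $L$, and
\[
\Delta v=2^{-j}(v-g)\le2^{-j}v .
\]
Take $\nu=\nu_j$ in \eqref{eq:pde} and use $0\le\widetilde k\le2k$. At every point of $X$,
\[
\partial_t(v*k)=\tfrac12(\Delta v)*\widetilde k+\frac1{2t}\,v*b\le2^{-j}\,v*k+\frac1{2t}\,v*|b| .
\]
By Gr\"onwall's inequality, for $0<\epsilon<t\le2^{j+2}$,
\[
v*k_{\nu_j,t}\le e^4\bigl(v*k_{\nu_j,\epsilon}+v*B_j\bigr).
\]
By Lemma \ref{lem:pde}, $v*k_{\nu_j,\epsilon}\to v$ almost everywhere along a sequence $\epsilon\to0$. Since $v\le P^*g$ and $v*B_j\le\mathcal Eg$, we arrive at
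\[
\sup_{t\in I_j}v*k_{\nu_j,t}\le e^4\bigl(P^*g+\mathcal Eg\bigr).
\]
Together with \eqref{eq:Q}, this proves the pointwise bound.

The operator $\mathcal E$ is positive, so $\|\mathcal Eg(x)\|_Z\le\mathcal E(\|g\|_Z)(x)$. Thus \eqref{eq:crude} follows from \eqref{eq:E} and Theorem \ref{thm:heat}, first for simple functions and then by density.
\end{proof}

Here and below, the passage from simple functions to all of $L^p(X;Z)$ is routine. One restricts the supremum to finitely many parameters, extends the inequality by density, and then uses monotone convergence. The last step is allowed because UMD lattices are reflexive.

\begin{prop}\label{prop:interp}
Let $Z_0$ be a UMD lattice on $\Omega$, let $0<\theta<1$ and $1<p_0<\infty$, and suppose that
\[
Z=[Z_0,L^2(\Omega)]_\theta,\qquad\frac1p=\frac{1-\theta}{p_0}+\frac\theta2 .
\]
Then $\|\Sm f\|_{L^p(X;Z)}\le C(p_0,\theta,Z_0)\|f\|_{L^p(X;Z)}$.
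\end{prop}

\begin{proof}
Choose $m=\lceil4/\theta\rceil$. Let $J$ be a finite set of pairs $(j,t)$ with $t\in I_j$. For $l\ge1$ consider the linear operator
\[
T_lf=\bigl((Q_{j,l}f)*k_{\nu_j,t}\bigr)_{(j,t)\in J}.
\]
By Proposition \ref{prop:L2} and Fubini's theorem, it maps $L^2(X;L^2(\Omega))$ to $L^2(X;L^2(\Omega;\ell^\infty(J)))$ with norm at most $C(m)2^{l(1-m/2)}$. By \eqref{eq:crude}, it maps $L^{p_0}(X;Z_0)$ to $L^{p_0}(X;Z_0(\ell^\infty(J)))$ with norm at most $C(m,p_0,Z_0)2^l$.

The complex interpolation space of index $\theta$ between the two domains is $L^p(X;Z)$. The one between the two targets embeds in $L^p(X;Z(\ell^\infty(J)))$, with norm independent of $J$; see \cite[\S13]{Ca}. Letting $J$ increase, we obtain
\[
\|M_lf\|_{L^p(X;Z)}\le C(p_0,\theta,Z_0)\,2^{l(1-\theta m/2)}\|f\|_{L^p(X;Z)}\qquad(l\ge1).
\]
By the choice of $m$, the power of $2$ is at most $2^{-l}$. The term $l=0$ is bounded by \eqref{eq:crude}, since $Z$ is a UMD lattice. Summing in \eqref{eq:decomp} finishes the proof.
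\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It remains to choose the sequence $(\nu_j)$ so that $\Sm$ dominates $\M$.

\begin{lemma}\label{lem:majorant}
For every symmetric space $X$ there is a real sequence $(\nu_j)_{j\in\Z}$ such that $\M f\le18\,\Sm|f|$ for all $f$.
\end{lemma}

\begin{proof}
Let $V(r)=|B(o,r)|$ and $D(r)=rV'(r)/V(r)$. We need two monotonicity properties.

First, the function
\[
(H,r)\mapsto\mathbf 1_{\fa^+}(H)\,\mathbf 1_{\{|H|\le r\}}\prod_\alpha(\sinh\alpha(H))^{m_\alpha}
\]
is log-concave. By \eqref{eq:polar} and Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pr}, $V$ is log-concave. So $D(r)/r$ is nonincreasing.

Second, substituting $H=rH'$ in \eqref{eq:polar} shows that $V$ is a power series in $r$ with nonnegative coefficients. Thus $\log V(e^s)$ is convex in $s$, and $D$ is nondecreasing.

Let $\tau(r)=r^2/D(r)$. Since $\tau(r)/r$ is positive and nondecreasing, $\tau$ is an increasing bijection of $(0,\infty)$. Define $r_j$ by $\tau(r_j)=2^j$, and put $\nu_j=D(r_j)/2$. Then $r_{j+1}\le2r_j$.

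Given $r>0$, choose $j$ with $r_j\le r\le r_{j+1}$ and set
\[
t=\frac{r^2}{D(r_j)}=2^j\Bigl(\frac r{r_j}\Bigr)^2\in I_j,\qquad\beta=\frac{D(r)}{D(r_j)}\in[1,2].
\]
Then $u=\Phi/t-\nu_j=(\Phi-r^2/2)/t$. As a function of $r^2/2$, the function $\log V$ has the decreasing derivative $D(r)/r^2$, so it is concave. Comparing it with its tangent line, we get
\[
|\{u\le s\}|\le V(r)\,e^{\beta s}\qquad(s\in\R).
\]
Since $-w'\le3w$, it follows that
\[
c_{\nu_j,t}=\int_\R-w'(s)\,|\{u\le s\}|\,ds\le3V(r)\Bigl(\int_{-\infty}^0e^{s/2}ds+\int_0^\infty e^{-s}ds\Bigr)=9V(r).
\]
On $B(o,r)$ we have $u\le0$, so $w(u)\ge\frac12$. Therefore $\mathbf 1_{B(o,r)}/V(r)\le18\,k_{\nu_j,t}$, and the lemma follows by $G$-invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\theta=\theta(p,q)>0$ so small that the exponents defined by
\[
\frac1p=\frac{1-\theta}{p_0}+\frac\theta2,\qquad\frac1q=\frac{1-\theta}{q_0}+\frac\theta2
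\]
lie in $(1,\infty)$. Then $\ell^{q_0}$ is a UMD lattice and $\ell^q=[\ell^{q_0},\ell^2]_\theta$. The theorem follows from Lemma \ref{lem:majorant} and Proposition \ref{prop:interp}, whose constant now depends only on $p$ and $q$.
\end{proof}

\subsection{UMD lattice-valued maximal function}
We use a theorem of Rubio de Francia \cite{R2}, which plays the same role in \cite{DK,GG}. It states that for every UMD lattice $Z$ on $\Omega$ there are a UMD lattice $Z_1$ on $\Omega$ and a number $\theta_1\in(0,1)$ such that $Z=[Z_1,L^2(\Omega)]_{\theta_1}$, with equivalent norms.

\begin{proof}[Proof of Theorem \ref{thm:UMD}]
Choose $0<\theta<\theta_1$ so small that $1/p=(1-\theta)/p_0+\theta/2$ defines an exponent $p_0\in(1,\infty)$. Define $\eta\in(0,1)$ by $1-\theta_1=(1-\eta)(1-\theta)$, and let $Z_0=[Z_1,L^2(\Omega)]_\eta$. Then $Z_0$ is a UMD lattice, and $Z=[Z_0,L^2(\Omega)]_\theta$ by reiteration \cite{Ca}. These choices depend only on $p$ and $Z$. Lemma \ref{lem:majorant} and Proposition \ref{prop:interp} now give
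\[
\|\M f\|_{L^p(X;Z)}\le18\,\|\Sm|f|\|_{L^p(X;Z)}\le C(p,Z)\,\|f\|_{L^p(X;Z)} .\qedhere
\]
\end{proof}

\subsection*{Concluding remarks}
A probability density on $X$ that is a nonincreasing function of $d(x,o)$ is an average of normalized indicators of balls. Hence Theorems \ref{thm:main} and \ref{thm:UMD} hold, with the same constants, for the supremum over all such kernels. This includes the normalized Gaussians $\exp(-d(x,o)^2/2t)$, which differ from the heat kernel when $X$ is not flat.

The order $m$ in Proposition \ref{prop:interp} tends to infinity as $p\to1$. Our argument therefore says nothing about the uniformity of the constant in Str\"omberg's weak type $(1,1)$ inequality.

\begin{thebibliography}{99}

\bibitem{BL} S. G. Bobkov and M. Ledoux, \emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. 10 (2000), 1028--1052.

\bibitem{Bo} J. Bourgain, \emph{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. 108 (1986), 1467--1476.

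\bibitem{Ca} A. P. Calder\'on, \emph{Intermediate spaces and interpolation, the complex method}, Studia Math. 24 (1964), 113--190.

\bibitem{CS} J.-L. Clerc and E. M. Stein, \emph{$L^p$-multipliers for noncompact symmetric spaces}, Proc. Nat. Acad. Sci. U.S.A. 71 (1974), 3911--3912.

\bibitem{DK} L. Deleaval and C. Kriegler, \emph{Dimension free bounds for the vector-valued Hardy--Littlewood maximal operator}, Rev. Mat. Iberoam. 35 (2019), 101--123.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971), 107--115.

\bibitem{GG} P. Ganguly and A. Ghosh, \emph{Dimension free estimates for the vector-valued Hardy--Littlewood maximal function on the Heisenberg group}, arXiv:2503.15291.

\bibitem{He1} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem{He2} S. Helgason, \emph{Geometric Analysis on Symmetric Spaces}, 2nd ed., Amer. Math. Soc., 2008.

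\bibitem{HNW} M. Hormozi, J. Niksi\'nski and B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{JS} K. Jin and Q. Su, \emph{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

\bibitem{Li} H.-Q. Li, \emph{Centered Hardy--Littlewood maximal function on hyperbolic spaces, $p>1$}, arXiv:1304.3261.

\bibitem{LL} H.-Q. Li and N. Lohou\'e, \emph{Fonction maximale centr\'ee de Hardy--Littlewood sur les espaces hyperboliques}, Ark. Mat. 50 (2012), 359--378.

\bibitem{MS} D. M\"uller and A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups}, Israel J. Math. 141 (2004), 315--340.

\bibitem{Pr} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

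\bibitem{R1} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. 53 (1986), 395--404.

\bibitem{R2} J. L. Rubio de Francia, \emph{Martingale and integral transforms of Banach space valued functions}, in: Probability and Banach Spaces, Lecture Notes in Math. 1221, Springer, 1986, 195--222.

\bibitem{St1} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Stud. 63, Princeton Univ. Press, 1970.

\bibitem{St2} E. M. Stein, \emph{The development of square functions in the work of A. Zygmund}, Bull. Amer. Math. Soc. (N.S.) 7 (1982), 359--376.

\bibitem{SS} E. M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{Str} J.-O. Str\"omberg, \emph{Weak type $L^1$ estimates for maximal functions on non-compact symmetric spaces}, Ann. of Math. (2) 114 (1981), 115--126.

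\bibitem{X} Q. Xu, \emph{$H^\infty$ functional calculus and maximal inequalities for semigroups of contractions on vector-valued $L_p$-spaces}, Int. Math. Res. Not. IMRN (2015), 5715--5732.

\bibitem{Z} J. Zienkiewicz, \emph{Estimates for the Hardy--Littlewood maximal function on the Heisenberg group}, Colloq. Math. 103 (2005), 199--205.

\end{thebibliography}

\end{document}
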